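\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cl}{\mathsf{cl}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\Real}{\mathsf{Re}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\re}{\upharpoonright}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CCC}{\mathbb{C}}
\newcommand{\DDD}{\mathbb{D}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\cccc}{\mathfrak{c}}

\begin{document}

\title{A uniquely homogeneous continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
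We construct in $\ZFC$ an infinite compact Hausdorff space $K$ such that, for all $x,y\in K$, exactly one homeomorphism of $K$ sends $x$ to $y$. This answers a question of Arhangel'skii and van Mill, and shows that metrizability cannot be dropped from a theorem of Barit and Renaud. The space $K$ is a separable, first-countable, locally connected continuum, obtained by putting a new topology on the group of rotations of the sphere. We also determine the homeomorphisms of $K^\omega$, and we obtain $2^\cccc$ pairwise non-homeomorphic uniquely homogeneous continua.
\end{abstract}

\maketitle

\section{Introduction}

A space $X$ is \emph{uniquely homogeneous} if, given $x,y\in X$, exactly one homeomorphism $f:X\longrightarrow X$ satisfies $f(x)=y$.\footnote{\,All spaces are assumed to be Hausdorff. A \emph{continuum} is a compact connected space, not necessarily metrizable.} Spaces with at most two points have this property, and we will call them \emph{trivial}. The notion goes back to Burgess, who asked in 1955 whether a non-trivial metrizable continuum can be uniquely homogeneous (see \cite{burgess}).

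Ungar gave a negative answer in the finite-dimensional case (see \cite{ungar}). The restriction on the dimension was then removed by the following result (see \cite{baritrenaud}).

\begin{theorem}[Barit, Renaud]\label{baritrenaudmain}
Every uniquely homogeneous locally compact separable metrizable space is trivial.
\end{theorem}

The situation changes if one gives up local compactness (see \cite{vanmillgroup}).

\begin{theorem}[van Mill]\label{vanmillmain}
There exists an infinite separable metrizable topological group whose only homeomorphisms are the translations.
\end{theorem}

An example that is not a topological group appeared in \cite{vanmillnotgroup}. Later, Arhangel'skii and van Mill showed that every non-trivial uniquely homogeneous space is connected, and they produced a large family of further examples (see \cite{avmunique}). None of these spaces is compact. On the other hand, the proof of Theorem \ref{baritrenaudmain} depends on the theorem of Effros on transitive actions, which is not available for non-metrizable compact spaces. So Arhangel'skii and van Mill asked whether there exists a non-trivial compact uniquely homogeneous space (see \cite{avmunique} and the survey \cite{avmsurvey}). As far as we know, not even a consistent example has been given.

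To answer this question, one needs a space which has a prescribed group of symmetries and no others. A related phenomenon appears in the following result (see \cite{mvmz}), in which the unavoidable symmetries are the permutations of the coordinates.

\begin{theorem}[Medini, van Mill, Zdomskyy]\label{mvmzmain}
Add $\omega_1$ Cohen reals, and let $Z\subseteq 2^\omega$ consist of these reals. If $f:Z^\omega\longrightarrow Z^\omega$ is a homeomorphism, then $f(z)$ is a rearrangement of the sequence $z$ for all $z$ in a comeager set, and on this set the rearrangement is a continuous function of $z$.
\end{theorem}

The idea behind Theorem \ref{mvmzmain} is that a homeomorphism is captured by a small model, and it has no freedom left at the points that are Cohen over this model. Whatever it does at such a point is decided by a finite condition, hence it does the same at the nearby generic points. A genericity argument in a similar spirit is one step in the proof of our main result, which needs no assumptions beyond $\ZFC$.

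\begin{theorem}\label{main}
There exists a topology on the group $\SO(3)$ such that the resulting space $K$ has the following properties:
\begin{enumerate}
\item\label{continuum} $K$ is a separable, first-countable, locally connected continuum,
\item\label{unique} The homeomorphisms of $K$ are precisely the left translations (hence $K$ is uniquely homogeneous),
\item\label{power} Every homeomorphism $f:K^\omega\longrightarrow K^\omega$ is of the form $f(z)(n)=g_nz(\varphi(n))$, where $\varphi$ is a permutation of $\omega$ and $g_n\in\SO(3)$ for $n\in\omega$.
\end{enumerate}
\end{theorem}
\begin{proof}
In Section 3 we define a space $K_a$ for every real number $a>0$. Set $K=K_1$. Property $(\ref{continuum})$ holds by Proposition \ref{basic}, which also shows that the left translations are homeomorphisms. By Theorem \ref{rigidity} there are no others, so Property $(\ref{unique})$ holds. Property $(\ref{power})$ is a special case of Theorem \ref{products}.
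\end{proof}

Our setting differs from that of \cite{mvmz} in two ways. First, we cannot discard the non-generic points of a compact space, and a conclusion that holds on a comeager set would not be enough. So we will take a Cohen point inside the closed set where the homeomorphism misbehaves, and deduce that this set is empty. Cohen points over countable models suffice for this purpose. This step is therefore a Baire category argument (Lemma \ref{cohen}), and this is why the result holds in $\ZFC$.

Second, the points of a homogeneous space cannot be told apart, so the rigidity has to come from pairs of points. We will replace each point of the sphere by a circle, whose elements are the ends of a family of spirals converging to that point. At a single point these spirals carry no information, since a homeomorphism of the sphere can straighten them. However, the way in which the spirals at two nearby points cross each other records the distance between the points (Lemma \ref{spirals}). Genericity supplies pairs of points at which a given homeomorphism respects both families of spirals on a common neighborhood.

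The space $K$ is a resolution in the sense of Fedorchuk (see \cite{fedorchuk} and \cite{watson}). Resolutions were used to build homogeneous compact spaces in \cite{fedorchukhomogeneous} and \cite{vanmillcharacter}, and the idea of replacing points of a surface by their circles of directions goes back to Filippov (see \cite{filippov} and \cite{kunen}). Circles of directions correspond to the value $a=0$, for which every diffeomorphism of the sphere would induce a homeomorphism. The new ingredients are the spirals and Lemma \ref{spirals}.

All the examples that we obtain (see Corollary \ref{many}) have weight at most $\cccc$. This suggests the following question.

\begin{question}
Are there uniquely homogeneous continua of arbitrarily large weight?
\end{question}

\section{Preliminaries and notation}

For general topology we refer to \cite{engelking}. Set $\DDD=\{z\in\CCC:|z|\leq 1\}$ and $\TTT=\{z\in\CCC:|z|=1\}$. A \emph{path} is a continuous function whose domain is an interval of $\RRR$. The \emph{oscillation} of a real-valued function is the diameter of its range.

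Let $\SSS=\{(z,t)\in\CCC\times\RRR:|z|^2+t^2=1\}$ be the unit sphere, with the great-circle distance $d$. We write $o=(0,1)$ for the north pole and $-x$ for the antipode of $x$. The \emph{longitude} of a point $(z,t)\neq\pm o$ is $\ell(z,t)=z/|z|$. Let $G=\SO(3)$ be the group of rotations of $\SSS$. We identify $\lambda\in\TTT$ with the rotation $(z,t)\mapsto(\lambda z,t)$, so that $\TTT$ is the stabilizer of $o$ and $1$ is the identity of $G$. The following notation will be in force throughout:
\begin{itemize}
\item $\pr:G\longrightarrow\SSS$ is defined by $\pr(g)=g(o)$,
\item $F_x=\pr^{-1}(x)$ is the \emph{fiber} over $x\in\SSS$.
\end{itemize}
Notice that $F_x=g\TTT$ whenever $g\in F_x$.

A \emph{meridian at $x$} is a half of a great circle joining $x$ to $-x$, without its endpoints. Let $\gamma$ be a path in $\SSS\setminus\{x,-x\}$, and let $g\in F_x$. There exists a continuous real-valued function $\theta$ such that
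$$
\exp(i\theta(t))=\ell(g^{-1}(\gamma(t)))
$$
for all $t$. We call $\theta$ the \emph{angle of $\gamma$ around $x$}. Given $a>0$, we call the function
$$
t\mapsto\theta(t)+\frac{a}{d(x,\gamma(t))}
$$
the \emph{$a$-phase of $\gamma$ around $x$}. Different choices of $g$ and $\theta$ only change these functions by an additive constant, which will never matter.

\begin{lemma}\label{meridian}
Let $\theta$ be the angle around $x$ of a path $\gamma:[t_0,t_1]\longrightarrow\SSS\setminus\{x,-x\}$. If $\gamma$ misses some meridian at $x$ on $(t_0,t_1)$, then $|\theta(t_1)-\theta(t_0)|\leq 2\pi$.
\end{lemma}
\begin{proof}
On $(t_0,t_1)$, the continuous function $\theta$ omits a coset of $2\pi\mathbb{Z}$.
\end{proof}

By a \emph{model} we will mean a countable elementary submodel of $H(\chi)$, where $\chi$ is a sufficiently large regular cardinal. Let $M$ be a model, and let $P\in M$ be a non-empty closed subset of $\SSS$. A point $x\in P$ is \emph{Cohen in $P$ over $M$} if it belongs to no closed nowhere dense subset of $P$ that is an element of $M$. Such points exist by the Baire category theorem. The next lemma resembles the forcing argument in \cite[Section 4]{mvmz}. Notice that $A$ is not required to be definable in any way.

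\begin{lemma}\label{cohen}
Let $x$ be Cohen in $P$ over $M$. If $A\in M$ and $x\in A\subseteq P$, then $\cl(A)$ is a neighborhood of $x$ in $P$.
\end{lemma}
\begin{proof}
The boundary of $\cl(A)$ in $P$ is a closed nowhere dense subset of $P$, and it is an element of $M$. Hence it does not contain $x$.
\end{proof}

\section{The space is a homogeneous continuum}

Fix $a>0$. Define $\sigma:\SSS\setminus\{o\}\longrightarrow\DDD\setminus\TTT$ by setting $\sigma(-o)=0$ and
$$
\sigma(y)=\left(1-\frac{d(o,y)}{\pi}\right)\ell(y)\exp\left(\frac{ia}{d(o,y)}\right)
$$
for $y\neq\pm o$. Then $\sigma$ is a homeomorphism, and $\sigma(\lambda(y))=\lambda\sigma(y)$ for $\lambda\in\TTT$. The preimages under $\sigma$ of the radii of $\DDD$ are the spirals mentioned in Section 1. Since $d(o,\sigma^{-1}(z))=\pi(1-|z|)$, the inverse of $\sigma$ extends to a continuous function $c:\DDD\longrightarrow\SSS$ such that $c^{-1}(o)=\TTT$.

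Given $g\in G$, define $s_g:G\longrightarrow\DDD$ by
$$
s_g(k)=
\left\{
\begin{array}{ll}
g^{-1}k & \textrm{if }k\in g\TTT,\\
\sigma(g^{-1}k(o)) & \textrm{if }k\notin g\TTT.
\end{array}
\right.
$$
Let $K_a$ be the set $G$ with the coarsest topology that makes every $s_g$ continuous. When two values of the parameter are involved, we will write $s^a_g$ instead of $s_g$. The following facts are immediate from the definitions:
\begin{itemize}
\item[(S1)] $s_{g\lambda}=\lambda^{-1}s_g$ for all $\lambda\in\TTT$,
\item[(S2)] $s_{wg}(wk)=s_g(k)$ for all $w,k\in G$,
\item[(S3)] $\pr=g\circ c\circ s_g$,
\item[(S4)] $s_g^{-1}(\lambda)=\{g\lambda\}$ for $\lambda\in\TTT$, while $s_g^{-1}(z)=F_{g(c(z))}$ for $z\in\DDD\setminus\TTT$.
\end{itemize}
In particular, $\pr:K_a\longrightarrow\SSS$ is continuous, and $s_g$ is constant on every fiber other than $g\TTT$.

\begin{proposition}\label{basic}
The space $K_a$ is a separable, first-countable, locally connected continuum, and every left translation is a homeomorphism of $K_a$. Furthermore, the following hold for every $g\in G$:
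\begin{itemize}
\item[(i)] The function $\lambda\mapsto g\lambda$ is a homeomorphism of the circle $\TTT$ onto $F_{g(o)}$,
\item[(ii)] The sets $\{k\in K_a:|s_g(k)-1|<1/n\}$ for $n\geq 1$ form a local base at $g$,
\item[(iii)] The set $K_a\setminus F_{g(o)}$ is dense in $K_a$.
\end{itemize}
\end{proposition}
\begin{proof}
The claim about translations follows from (S2). Pick $g_x\in F_x$ for $x\in\SSS$, and define $e:K_a\longrightarrow\DDD^\SSS$ by $e(k)(x)=s_{g_x}(k)$. By (S1) and (S4), the function $e$ is an embedding. We claim that its range is the closed set
$$
\{z\in\DDD^\SSS:g_x(c(z(x)))=g_{x'}(c(z(x')))\text{ for all }x,x'\in\SSS\}.
$$
One inclusion follows from (S3). For the other, assume that $g_x(c(z(x)))=y$ for all $x$. Then $z(y)\in\TTT$, and $z(x)=\sigma(g_x^{-1}(y))$ for $x\neq y$. This means that $z=e(g_yz(y))$. Hence $K_a$ is compact and Hausdorff.

By (S4), the function $s_g$ restricts to a continuous bijection from the compact set $F_{g(o)}$ onto $\TTT$, which proves (i). Since $s_g$ is a closed map and $s_g^{-1}(1)=\{g\}$, we also obtain (ii). By (i) and (S4), the closed surjection $s_g$ has connected point-preimages, so the preimage of every connected subset of $\DDD$ is connected (see \cite[Theorem 6.1.29]{engelking}). It follows that $K_a$ is connected, and so are the sets in (ii).

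Finally, each of the sets in (ii) contains $\pr^{-1}[U]$ for some non-empty open $U\subseteq\SSS$. Therefore $D\subseteq K_a$ is dense whenever $\pr[D]$ is dense in $\SSS$. This yields both separability and (iii).
\end{proof}

\section{Every homeomorphism permutes the fibers}

We will show that the fibers are the path-components of $K_a$. The reason is that two nearby points of the sphere see each other in opposite directions, as the next lemma makes precise.

\begin{lemma}\label{opposite}
There exists a neighborhood $V$ of $1$ in the usual topology of $G$ such that $|s_1(w)+s_1(w^{-1})|<1$ for every $w\in V\setminus\TTT$.
\end{lemma}
\begin{proof}
Assume that $w(o)\neq\pm o$. Let $\rho$ be the rotation that sends $o$ to $w(o)$ and whose axis is perpendicular to both of these vectors. Then $\lambda=\rho^{-1}w$ belongs to $\TTT$. The points $\rho(o)$ and $\rho^{-1}(o)$ have the same distance from $o$ and opposite longitudes, so $\sigma(\rho^{-1}(o))=-\sigma(\rho(o))$. Since $w^{-1}=\lambda^{-1}\rho^{-1}$, it follows that $s_1(w^{-1})=-\lambda^{-1}s_1(w)$, hence
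$$
|s_1(w)+s_1(w^{-1})|\leq |1-\lambda|.
$$
The angle of $\rho$ is $d(o,w(o))$. So, as $w$ tends to $1$ in the usual topology, both $\rho$ and $\lambda$ tend to $1$.
\end{proof}

\begin{lemma}\label{paths}
The path-components of $K_a$ are the fibers.
\end{lemma}
\begin{proof}
The fibers are circles by Proposition \ref{basic}. So let $X$ be the range of a continuous function $[0,1]\longrightarrow K_a$, and suppose that $P=\pr[X]$ has more than one point. Being connected, $P$ has no isolated points. The space $X$ is a Hausdorff continuous image of $[0,1]$, so it has a countable base $\BB$. Pick $g_y\in X\cap F_y$ for $y\in P$. Let $V$ be given by Lemma \ref{opposite}, and let $\EE$ be a finite cover of $G$ such that $E^{-1}E\subseteq V$ for every $E\in\EE$.

Let $M$ be a model containing $a$, $P$, $\BB$, $\EE$ and $\langle g_y:y\in P\rangle$, and let $x$ be Cohen in $P$ over $M$. Since $s_{g_x}(g_x)=1$, we can find $B\in\BB$ and $E\in\EE$ such that $x$ belongs to
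$$
A=\{y\in P:g_y\in B\cap E\text{ and }\Real(s_{g_y}(k))>1/2\text{ for all }k\in B\}.
$$
Notice that $A\in M$. By Lemma \ref{cohen}, there exists $y\in A\setminus\{x\}$. Then $w=g_x^{-1}g_y$ belongs to $V\setminus\TTT$. However, both $s_1(w)=s_{g_x}(g_y)$ and $s_1(w^{-1})=s_{g_y}(g_x)$ have real part greater than $1/2$. This contradicts the choice of $V$.
\end{proof}

We will say that $f:K_a\longrightarrow K_b$ \emph{covers} $h:\SSS\longrightarrow\SSS$ if $\pr\circ f=h\circ\pr$.

\begin{corollary}\label{covers}
Every homeomorphism $f:K_a\longrightarrow K_b$ covers a homeomorphism $h:\SSS\longrightarrow\SSS$.
\end{corollary}
\begin{proof}
By Lemma \ref{paths}, the function $f$ covers a bijection $h$. Both $h$ and $h^{-1}$ are continuous because $\pr$ is a quotient map.
\end{proof}

\begin{lemma}\label{uniquecover}
If two continuous functions $f,f':K_a\longrightarrow K_b$ cover the same injection $h$, then $f=f'$.
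\end{lemma}
\begin{proof}
Fix $x\in\SSS$ and $g\in F_{h(x)}$. If $k\notin F_x$, then $f(k)$ and $f'(k)$ lie in a common fiber other than $F_{h(x)}$, so $s^b_g(f(k))=s^b_g(f'(k))$. Since $K_a\setminus F_x$ is dense, the same equality holds for $k\in F_x$. But $s^b_g$ is injective on $F_{h(x)}$, hence $f$ and $f'$ agree on $F_x$.
\end{proof}

\section{Two families of spirals determine a distance}

This section is only concerned with the geometry of the sphere. To motivate the next lemma, consider a short arc of a great circle, parametrized by arc length on $[0,r]$. Its $a$-phases around its two endpoints are $a/t$ and $a/(r-t)$. We will show that if the $b$-phases of an arbitrary small arc look roughly like these, then the distance between its endpoints is at most about $br/a$. The difficulty is that the arc might wind many times around its endpoints.

\begin{lemma}\label{spirals}
Let $a,b,r>0$ and $\varepsilon\in\{-1,1\}$. Let $\gamma:[0,r]\longrightarrow\SSS$ be an injective path whose range has diameter less than $\min\{1,b/(24\pi)\}$, and set $u=\gamma(0)$ and $v=\gamma(r)$. Let $\Phi_u$ be the $b$-phase of $\gamma\re(0,r]$ around $u$, and let $\Phi_v$ be the $b$-phase of $\gamma\re[0,r)$ around $v$. Assume that the functions
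$$
\Phi_u(t)-\frac{\varepsilon a}{t}\quad\text{and}\quad\Phi_v(t)-\frac{\varepsilon a}{r-t}
$$
have oscillation at most $4\pi$. Then
$$
\frac{a}{r}\leq\frac{b}{d(u,v)}+6\pi.
$$
\end{lemma}
\begin{proof}
Set $R=d(u,v)$, $N=b/R$ and $C=6\pi$, and observe that $N>4C$. Define
$$
p(t)=\frac{b}{d(u,\gamma(t))}\text{ for }t\in(0,r]\quad\text{and}\quad q(t)=\frac{b}{d(v,\gamma(t))}\text{ for }t\in[0,r),
$$
so that $p(r)=q(0)=N$. We will use three subsets of the great circle through $u$ and $v$:
\begin{itemize}
\item $I$ is the shorter closed arc between $u$ and $v$,
\item $L_u$ is the meridian at $u$ that points away from $v$,
\item $L_v$ is the meridian at $v$ that points away from $u$.
\end{itemize}
Since the range of $\gamma$ has diameter less than $1$, we have $d(v,\gamma(t))=d(u,\gamma(t))+R$ whenever $\gamma(t)\in L_u$, and $d(u,\gamma(t))=d(v,\gamma(t))+R$ whenever $\gamma(t)\in L_v$. Also notice that $I\cup L_u$ contains the meridian at $v$ that passes through $u$. Therefore, Lemma \ref{meridian} and the assumption on the oscillations yield the following estimates.
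\begin{itemize}
\item[(P)] If $0<t_0<t_1\leq r$ and $\gamma$ misses $L_u$ on $(t_0,t_1)$, then
$$
\left|p(t_0)-p(t_1)-\varepsilon\left(\frac{a}{t_0}-\frac{a}{t_1}\right)\right|\leq C.
$$
\item[(Q)] If $0\leq t_0<t_1<r$ and $\gamma$ misses at least one of the two sets $L_v$ and $I\cup L_u$ on $(t_0,t_1)$, then
$$
\left|q(t_1)-q(t_0)-\varepsilon\left(\frac{a}{r-t_1}-\frac{a}{r-t_0}\right)\right|\leq C.
$$
\end{itemize}
In both cases, the quantity that is multiplied by $\varepsilon$ is positive.

First we show that $\varepsilon=1$. Suppose that $\varepsilon=-1$. Let $t_1$ be least such that $d(u,\gamma(t_1))=R/2$, and let $t_0<t_1$ be greatest such that $d(u,\gamma(t_0))=R/4$. Then $R/4\leq d(u,\gamma(t))\leq R/2$ for $t\in[t_0,t_1]$, so $\gamma$ misses $L_v$ on this interval. Let $\theta$ be the angle of $\gamma\re(0,r]$ around $u$. Since $\theta(t)+p(t)+a/t$ has oscillation at most $4\pi$, we see that
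$$
\theta(t_1)-\theta(t_0)\geq p(t_0)-p(t_1)-4\pi=2N-4\pi>3\pi.
$$
Hence there are $t'<t''$ in $[t_0,t_1]$ such that $\gamma(t')\in L_u$ and $\gamma(t'')$ lies on the opposite meridian at $u$. Then $q(t')<N$. Furthermore $\gamma(t'')\in I$ and $d(v,\gamma(t''))\leq 3R/4$, so $q(t'')\geq 4N/3$. Thus $q(t'')-q(t')>N/3>C$, while (Q) gives $q(t'')-q(t')\leq C$. This contradiction shows that $\varepsilon=1$. In particular, (P) implies $p(t_1)\leq p(t_0)+C$, and (Q) implies $q(t_1)\geq q(t_0)-C$.

Let $m\in(0,r)$ be least such that $d(u,\gamma(m))=d(v,\gamma(m))$. On $[0,m]$ the path is at least as close to $u$ as to $v$, so it misses $L_v$. It follows from (Q) that $q(m)\geq N-C$.

Next, we claim that $\gamma$ misses $L_u$ on $[m,r]$. Suppose not, and let $t^\ast\in[m,r]$ be least such that $\gamma(t^\ast)\in L_u$. This number exists because $L_u$ is closed in $\SSS\setminus\{u,-u\}$, and clearly $m<t^\ast<r$. Let $t'$ be the greatest element of $\{m\}\cup\{t\in[m,t^\ast]:\gamma(t)\in I\}$. Then $t'<t^\ast$. We also have $q(t')\geq N-C$, because $q(t)\geq N$ whenever $\gamma(t)\in I$. Since $\gamma$ misses $I\cup L_u$ on $(t',t^\ast)$, we deduce from (Q) that
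$$
q(t^\ast)\geq N-2C>N/2.
$$
So $d(v,\gamma(t^\ast))<2R$, hence $d(u,\gamma(t^\ast))=d(v,\gamma(t^\ast))-R<d(v,\gamma(t^\ast))/2$. Therefore
$$
p(t^\ast)-q(t^\ast)>q(t^\ast)>2C.
$$
Now let $t''$ be the greatest element of $[m,t^\ast]$ at which $p$ and $q$ are equal. Then $p>q$ on $(t'',t^\ast]$, so $\gamma$ misses both $L_u$ and $L_v$ on $(t'',t^\ast)$. By (P) and (Q),
$$
p(t^\ast)-q(t^\ast)\leq(p(t'')+C)-(q(t'')-C)=2C.
$$
This contradiction proves the claim.

Finally, the triangle inequality gives $p(m)=q(m)\leq 2N$. By applying (P) on $[m,r]$ and (Q) on $[0,m]$, we obtain
$$
\frac{a}{m}-\frac{a}{r}\leq N+C\quad\text{and}\quad\frac{a}{r-m}-\frac{a}{r}\leq N+C.
$$
One of the numbers $m$ and $r-m$ is at most $r/2$, hence $a/r\leq N+C$.
\end{proof}

\section{Every homeomorphism is a translation}

Throughout this section, $f:K_a\longrightarrow K_b$ is a homeomorphism, and $h:\SSS\longrightarrow\SSS$ is the homeomorphism covered by $f$ (see Corollary \ref{covers}).

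Let $n\geq 1$ and $\varepsilon\in\{-1,1\}$. We will say that $x\in\SSS$ \emph{has type $(n,\varepsilon)$} if the following conditions hold for every path $\gamma$ in $\{y\in\SSS:0<d(x,y)<1/n\}$:
\begin{itemize}
\item The path $h\circ\gamma$ misses $-h(x)$,
\item If $\Phi$ is the $a$-phase of $\gamma$ around $x$ and $\Phi'$ is the $b$-phase of $h\circ\gamma$ around $h(x)$, then $\Phi'-\varepsilon\Phi$ has oscillation at most $4\pi$.
\end{itemize}

\begin{lemma}\label{type}
Every point of $\SSS$ has some type.
\end{lemma}
\begin{proof}
Fix $x\in\SSS$, $g\in F_x$ and $g'\in F_{h(x)}$. By Proposition \ref{basic}, the formula $\psi(\lambda)=s^b_{g'}(f(g\lambda))$ defines a homeomorphism $\psi:\TTT\longrightarrow\TTT$. Write $\psi(\exp(it))=\exp(i\Psi(t))$, where $\Psi:\RRR\longrightarrow\RRR$ is a homeomorphism. Let $\varepsilon\in\{-1,1\}$ be the degree of $\psi$. Then $\varepsilon\Psi$ is increasing and $\Psi(t)-\varepsilon t$ has period $2\pi$. It follows that $\Psi(t)-\varepsilon t$ has oscillation at most $2\pi$.

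Consider the functions
$$
\mu(k)=\frac{s^a_g(k)}{|s^a_g(k)|}\quad\text{and}\quad\mu'(k)=\frac{s^b_{g'}(f(k))}{|s^b_{g'}(f(k))|}.
$$
Let $W$ be the open set of all $k\in K_a$ such that both are defined at $k$ and $\mu'(k)\neq-\psi(\mu(k))$. Since $\mu'=\psi\circ\mu$ on $F_x$, we have $F_x\subseteq W$. As $\pr$ is a closed map, there exists $n\geq 1$ such that $F_y\subseteq W$ whenever $d(x,y)<1/n$. We claim that $x$ has type $(n,\varepsilon)$.

Let $\gamma$ be a path as in the definition. Since $\mu'$ is defined on $F_{\gamma(t)}$, we have $h(\gamma(t))\neq-h(x)$ for all $t$. If we compute $\Phi$ and $\Phi'$ using $g$ and $g'$ respectively, then $\mu(k)=\exp(i\Phi(t))$ and $\mu'(k)=\exp(i\Phi'(t))$ for $k\in F_{\gamma(t)}$. So the continuous function $\Phi'-\Psi\circ\Phi$ omits all odd multiples of $\pi$, hence it has oscillation at most $2\pi$. It remains to observe that $\Phi'-\varepsilon\Phi=(\Phi'-\Psi\circ\Phi)+(\Psi\circ\Phi-\varepsilon\Phi)$.
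\end{proof}

\begin{lemma}\label{lipschitz}
The inequality $d(h(y),h(y'))\leq (b/a)\,d(y,y')$ holds for all $y,y'\in\SSS$.
\end{lemma}
\begin{proof}
Fix $\Lambda>b/a$. It will be enough to show that $h$ is $\Lambda$-Lipschitz. Let $P$ be the closed set of all points of $\SSS$ that have no neighborhood on which $h$ is $\Lambda$-Lipschitz. By subdividing compact subarcs and passing to the limit at the endpoints, one sees that
\begin{itemize}
\item[$(\ast)$] If a shortest arc from $y$ to $y'$ misses $P$, except possibly at its endpoints, then $d(h(y),h(y'))\leq\Lambda\, d(y,y')$.
\end{itemize}
So we only have to show that $P$ is empty.

Suppose that $P\neq\varnothing$. Let $M$ be a model containing $a$, $b$, $h$ and $P$, and let $x$ be Cohen in $P$ over $M$. By Lemma \ref{type}, the point $x$ has some type $(n,\varepsilon)$. The set $A$ of all points of $P$ that have type $(n,\varepsilon)$ is an element of $M$. By Lemma \ref{cohen}, every sufficiently small open ball $U$ centered at $x$ satisfies the following conditions:
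\begin{itemize}
\item $P\cap U\subseteq\cl(A)$,
\item $\diam(U)<1/n$ and $a-6\pi\,\diam(U)>b/\Lambda$,
\item $\diam(h[U])<\min\{1,b/(24\pi)\}$.
\end{itemize}
Fix such a ball, and notice that it contains the shortest arc between any two of its points.

Let $y,y'\in A\cap U$ be distinct, and set $r=d(y,y')$. Let $\gamma:[0,r]\longrightarrow U$ be the shortest arc from $y$ to $y'$, parametrized by arc length. The angles of $\gamma\re(0,r]$ around $y$ and of $\gamma\re[0,r)$ around $y'$ are constant, so the corresponding $a$-phases are $a/t$ and $a/(r-t)$. Since both $y$ and $y'$ have type $(n,\varepsilon)$, Lemma \ref{spirals} applies to $h\circ\gamma$. Therefore
$$
\frac{b}{d(h(y),h(y'))}\geq\frac{a-6\pi r}{r}>\frac{b}{\Lambda r}.
$$
This shows that $h$ is $\Lambda$-Lipschitz on $A\cap U$. By continuity, it is $\Lambda$-Lipschitz on $P\cap U$.

Now let $y,y'\in U$ be arbitrary. If the shortest arc from $y$ to $y'$ misses $P$, then $(\ast)$ applies. Otherwise, let $z$ and $z'$ be the first and the last point of this arc that belong to $P$. Using $(\ast)$ for the pairs $y,z$ and $z',y'$, and the previous paragraph for the pair $z,z'$, we obtain
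$$
d(h(y),h(y'))\leq\Lambda\,(d(y,z)+d(z,z')+d(z',y'))=\Lambda\, d(y,y').
$$
Hence $h$ is $\Lambda$-Lipschitz on $U$, which is impossible because $x\in P$.
\end{proof}

\begin{theorem}\label{rigidity}
Let $a,b>0$, and let $f:K_a\longrightarrow K_b$ be a homeomorphism. Then $a=b$, and there exists $g\in G$ such that $f(k)=gk$ for every $k\in K_a$.
\end{theorem}
\begin{proof}
By applying Lemma \ref{lipschitz} to $f$ and to $f^{-1}$, we see that $h$ multiplies all distances by $b/a$. Since $h$ maps $\SSS$ onto itself, it follows that $a=b$ and $h$ is an isometry. After composing $f$ with a left translation, we can therefore assume that $h$ is either the identity or the reflection $(z,t)\mapsto(\bar{z},t)$. In the first case, $f$ is the identity by Lemma \ref{uniquecover}.

It remains to rule out the reflection. Given $t\in(0,\pi)$, let $y_t$ be the point such that $d(o,y_t)=t$ and $\ell(y_t)=\exp(-ia/t)$, and pick $k_t\in F_{y_t}$. Then $s_1(k_t)=1-t/\pi$, so $k_t$ converges to $1$ in $K_a$ as $t\to 0$ by Proposition \ref{basic}. However, if $h$ is the reflection, then
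$$
s_1(f(k_t))=\sigma(h(y_t))=(1-t/\pi)\exp(2ia/t),
$$
which has no limit as $t\to 0$. This contradicts the continuity of $f$.
\end{proof}

\section{Every homeomorphism of a product permutes the coordinates}

The next result is an analogue of Theorem \ref{mvmzmain} in which a single permutation works at every point. The use of essential loops to separate the factors of a product is familiar from the study of products of Menger curves (see \cite{kuperberg}). Recall that a continuous function into a circle is \emph{essential} if it is not homotopic to a constant.

\begin{theorem}\label{products}
Let $X=\prod_{\alpha\in A}K_{a_\alpha}$ and $Y=\prod_{\beta\in B}K_{b_\beta}$, where $A$ and $B$ are non-empty, and let $f:X\longrightarrow Y$ be a homeomorphism. Then there exist a bijection $\varphi:B\longrightarrow A$ and $g_\beta\in G$ for $\beta\in B$ such that $a_{\varphi(\beta)}=b_\beta$ and $f(z)(\beta)=g_\beta z(\varphi(\beta))$ for all $\beta\in B$ and $z\in X$.
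\end{theorem}
\begin{proof}
By Lemma \ref{paths}, the path-components of $X$ are the tori $T_x=\prod_{\alpha\in A}F_{x(\alpha)}$ for $x\in\SSS^A$, and similarly for $Y$. So there exists a bijection $h:\SSS^A\longrightarrow\SSS^B$ such that $f[T_x]=T_{h(x)}$ for every $x$. Fix $\beta\in B$, and write $f_\beta(z)=f(z)(\beta)$. We claim that
\begin{itemize}
\item[$(\ast\ast)$] For every $x\in\SSS^A$ there exists $\alpha\in A$ such that $h(x')(\beta)=h(x)(\beta)$ whenever $x'(\alpha)=x(\alpha)$.
\end{itemize}

Fix $x$, set $y=h(x)(\beta)$, and pick $g\in F_y$. The function $f_\beta\re T_x:T_x\longrightarrow F_y$ has a continuous right inverse, so it is essential. By uniform continuity, it is homotopic to the function obtained by freezing all coordinates outside a suitable finite set. Hence it is essential on some finite-dimensional subtorus. The fundamental group of this subtorus is generated by the coordinate circles, so $f_\beta$ is essential on one of them. In other words, we can find $\alpha\in A$ and a point $w_0$ of $X'=\prod_{\alpha'\neq\alpha}K_{a_{\alpha'}}$ such that $k\mapsto f_\beta(k,w_0)$ is an essential function from $F_{x(\alpha)}$ to $F_y$.

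Given $w\in X'$, define $\eta_w:F_{x(\alpha)}\longrightarrow\DDD$ by $\eta_w(k)=s^{b_\beta}_g(f_\beta(k,w))$. By compactness, $\eta_w$ depends continuously on $w$ with respect to the supremum metric. By Lemma \ref{paths} and (S4), each $\eta_w$ is either constant or $\TTT$-valued. An essential $\TTT$-valued function has distance at least $1$ from every constant function and from every inessential $\TTT$-valued function. Since $X'$ is connected, it follows that every $\eta_w$ is $\TTT$-valued and essential. Hence $f_\beta[F_{x(\alpha)}\times X']\subseteq F_y$, which proves $(\ast\ast)$.

Given $\alpha\in A$, let $E_\alpha$ be the set of all $u\in\SSS$ such that $x\mapsto h(x)(\beta)$ is constant on $\{x\in\SSS^A:x(\alpha)=u\}$. If no $E_\alpha$ were equal to $\SSS$, then a point $x$ with $x(\alpha)\notin E_\alpha$ for every $\alpha$ would violate $(\ast\ast)$. So there exist $\varphi(\beta)\in A$ and $h_\beta:\SSS\longrightarrow\SSS$ such that
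$$
h(x)(\beta)=h_\beta(x(\varphi(\beta)))
$$
for all $x$. The same reasoning applied to $f^{-1}$ yields $\varphi':A\longrightarrow B$ and functions $h'_\alpha$ such that $h^{-1}(y)(\alpha)=h'_\alpha(y(\varphi'(\alpha)))$ for all $y\in\SSS^B$. By substituting each of these formulas into the other, one sees that $\varphi'$ is the inverse of $\varphi$ and $h'_{\varphi(\beta)}$ is the inverse of $h_\beta$.

If we freeze all coordinates except $\varphi(\beta)$, then $f_\beta$ becomes a continuous function $K_{a_{\varphi(\beta)}}\longrightarrow K_{b_\beta}$ that covers $h_\beta$. By Lemma \ref{uniquecover}, this function does not depend on the frozen values. So, up to the permutation $\varphi$, the bijection $f$ is the product of these functions. Hence each of them is a homeomorphism, and Theorem \ref{rigidity} concludes the proof.
\end{proof}

\begin{corollary}\label{many}
There exist $2^\cccc$ pairwise non-homeomorphic uniquely homogeneous continua, all of which are separable and locally connected.
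\end{corollary}
\begin{proof}
Consider the spaces $\prod_{a\in A}K_a$, where $A$ is a non-empty set of positive reals. They are locally connected continua by Proposition \ref{basic}, and they are separable because $|A|\leq\cccc$ (see \cite[Corollary 2.3.16]{engelking}). By Theorem \ref{products}, no two of them are homeomorphic, and the only homeomorphisms of $\prod_{a\in A}K_a$ are the left translations of the group $G^A$.
\end{proof}

\section{The problem for Polish spaces}

Theorem \ref{main} shows that Theorem \ref{baritrenaudmain} fails without metrizability. One could instead keep metrizability and weaken local compactness to completeness. This leads to the following question (see \cite{avmunique} and \cite{avmsurvey}), which we do not answer.

\begin{question}\label{polishquestion}
Is there a non-trivial uniquely homogeneous Polish space?
\end{question}

The multiplication of $K$ is continuous on one side only. We conclude by observing that, in the model of Theorem \ref{mvmzmain}, this cannot happen for a Polish example. We will need the following two results (see \cite{judahshelah} and \cite{soleckisrivastava} respectively).

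\begin{theorem}[Judah, Shelah]\label{deltaonetwo}
Assume that for every real $r$ there exists a Cohen real over $L[r]$. Then every $\mathbf{\Delta}^1_2$ subset of a Polish space has the Baire property.
\end{theorem}

\begin{theorem}[Solecki, Srivastava]\label{automatic}
Let $X$ be a group with a Polish topology. If the left translations are continuous and the right translations are Baire-measurable, then $X$ is a topological group.
\end{theorem}

The assumption of Theorem \ref{deltaonetwo} holds after adding $\omega_1$ Cohen reals, because each real of the extension is added by countably many of them. Recall that a group is \emph{Boolean} if each of its elements is its own inverse.

\begin{proposition}\label{boolean}
Assume that for every real $r$ there exists a Cohen real over $L[r]$. Then every non-empty uniquely homogeneous Polish space $X$ is homeomorphic to a Boolean topological group.
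\end{proposition}
\begin{proof}
Fix $e\in X$. Given $x\in X$, let $f_x$ be the homeomorphism of $X$ that sends $e$ to $x$. The formula $x\cdot y=f_x(y)$ makes $X$ into a group whose left translations are continuous.

Fix a complete metric on $X$ and a countable dense set $D$ containing $e$. Let $H\subseteq X^D\times X^D$ consist of the pairs $(f\re D,f^{-1}\re D)$, where $f$ is a homeomorphism of $X$. A pair belongs to $H$ exactly when both of its members have oscillation zero at every point of $X$, and both compositions of their continuous extensions fix every point of $D$. Hence $H$ is coanalytic. Given $y\in X$ and a Borel set $U\subseteq X$, we have $x\cdot y\in U$ if and only if there exists $(\xi,\xi')\in H$ such that $\xi(e)=x$ and the limit of $\xi$ at $y$ belongs to $U$. Since this also applies to $X\setminus U$, the set $\{x\in X:x\cdot y\in U\}$ is $\mathbf{\Delta}^1_2$.

By Theorems \ref{deltaonetwo} and \ref{automatic}, it follows that $X$ is a topological group. Its inversion is a homeomorphism that fixes $e$, so it must be the identity.
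\end{proof}

Therefore, a $\ZFC$ construction answering Question \ref{polishquestion} would have to produce, at least in the Cohen extension, a Polish version of the group in Theorem \ref{vanmillmain}.

\end{document}
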